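\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Prescribed scalar curvature]{Open manifolds and prescribed scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which functions on an open manifold of dimension $n\geq 3$ are scalar curvatures of complete metrics. We prove that the answer depends only on the sign of the function and on two sets of ends attached to it. This extends the Kazdan--Warner trichotomy to complete metrics on arbitrary open manifolds. In particular, if a manifold has one complete metric of uniformly positive scalar curvature, as $\R^n$ does, then every smooth function on it is the scalar curvature of a complete metric.
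\end{abstract}

\section{Introduction}

Wang \cite{W1,W2} asked whether $\R^3$ is the only contractible $3$-manifold with a complete metric of positive scalar curvature, and proved this when the fundamental group at infinity is trivial. Chodosh, Lai and Xu \cite{CLX} treated metrics of bounded geometry, and You and Zhang \cite{YZ} settled the general case. Thus, on any other contractible $3$-manifold, no nonnegative function is the scalar curvature of a complete metric. Results of this kind belong to an older and wider problem, which goes back to Kazdan and Warner (see \cite{KW1,KW2,K2}).

\vspace{2mm}

\noindent\textbf{Question:} \emph{Which smooth functions on an open manifold are scalar curvatures of complete Riemannian metrics?}

\vspace{2mm}

We call such functions \emph{realizable}. An open manifold is connected, non-compact and without boundary, and $\kappa_g$ denotes the scalar curvature of a metric $g$.

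On a closed manifold of dimension $n\geq3$, the answer is the trichotomy of Kazdan and Warner \cite{KW2,KW3}. A function which is negative somewhere is always realizable, and a nonnegative function $f\not\equiv0$ is realizable exactly when there is a metric of positive scalar curvature. They also proved that a function on $\R^2$ is realizable if and only if its lower limit at infinity is at most zero \cite{KW1}.

Much less has been known for open manifolds of dimension $n\geq3$. If completeness is dropped, every function occurs on an open submanifold of a closed manifold \cite{KW2}. Bland and Kalka \cite{BK} showed that the constant $-1$ is always realizable. There are many results within a fixed conformal class (for example \cite{Ni,AM}), where even constants may be unattainable \cite{Jin}. Positive constants have been realized on special manifolds by gluing \cite{Sch,MPU}. We know of no earlier answer to the Question even for $\R^n$.

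Let $\E(M)$ be the set of ends of $M$. To a function $f$ on $M$ we attach two subsets $\E_-(f)\subset\E_0(f)$ of $\E(M)$:
\begin{align*}
\E_-(f)&:=\{e \mid f \text{ takes a negative value in every neighborhood of } e\},\\
\E_0(f)&:=\{e \mid \liminf_{x\to e}f(x)\leq 0\}.
\end{align*}
Our main result is the following.

\begin{theorem}\label{A}
Let $M$ be an open manifold of dimension $n\geq3$, let $f_0$ be a realizable function on $M$, and let $f\in C^\infty(M)$. Assume that
\begin{enumerate}
\item $\E_-(f_0)\subset\E_-(f)$ and $\E_0(f_0)\subset\E_0(f)$;
\item either $f$ is negative somewhere, or $f_0\geq0$ and $f_0\not\equiv0$.
\end{enumerate}
Then $f$ is realizable.
\end{theorem}

Hence the realizability of $f$ depends only on the sets $\E_-(f)$ and $\E_0(f)$, and on whether $f$ is somewhere negative, identically zero, or neither. The size of $f$, its rate of growth or decay, and the shape of its zero set play no further role. No assumption is made on the topology of $M$.

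\vspace{2mm}

\emph{1.1 The trichotomy for open manifolds.} The first consequence describes three nested classes of functions.

\begin{corollary}\label{B}
Let $M$ be an open manifold of dimension $n\geq3$.
\begin{enumerate}
\item Every $f\in C^\infty(M)$ with $\E_-(f)=\E(M)$ is realizable.
\item If $M$ has a complete metric with $\kappa>0$, then every $f\in C^\infty(M)$ with $\E_0(f)=\E(M)$ is realizable. In particular, $M$ has a complete scalar-flat metric.
\item If $M$ has a complete metric with $\kappa\geq1$, then every $f\in C^\infty(M)$ is realizable. In particular, $M$ has a complete metric with $\kappa\equiv1$.
\end{enumerate}
\end{corollary}

We say that an end is \emph{positive} if some complete metric on $M$ has $\kappa\geq1$ near it. It is \emph{null} if it is not positive but some complete metric has $\kappa\geq0$ near it. Otherwise it is \emph{negative}.

\begin{corollary}\label{C}
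Let $M$ be an open manifold of dimension $n\geq3$ with finitely many ends, and let $f\in C^\infty(M)$.
\begin{enumerate}
\item If $f$ is negative somewhere, it is realizable if and only if every null end lies in $\E_0(f)$ and every negative end lies in $\E_-(f)$.
\item If $f\geq0$ and $f\not\equiv0$, it is realizable if and only if $M$ has a complete metric with $\kappa>0$ and $\E_0(\kappa)\subset\E_0(f)$.
\item The function $0$ is realizable if and only if $M$ has a complete metric which is Ricci-flat or has $\kappa>0$.
\end{enumerate}
Items (2) and (3) hold for any number of ends.
\end{corollary}

As in the closed case, these statements reduce the Question to existence problems for positive or nonnegative scalar curvature. They do not solve those problems. Where the obstructions are known, one obtains explicit lists, and we give several in the Appendix. In dimension three we obtain the following.

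\begin{corollary}\label{D}
Every smooth function on an open orientable $3$-manifold $M$ is realizable if and only if $M$ is a possibly infinite connected sum of spherical $3$-manifolds and copies of $\mathbb S^2\times\mathbb S^1$.

Every smooth function on $\R^3$ is realizable. On any other contractible open $3$-manifold, every smooth function which is negative along some divergent sequence is realizable, and no nonnegative function is.
\end{corollary}

So the theorems of \cite{W1,W2,YZ} leave no room for error in the sign. The Whitehead manifold has a complete metric with $\kappa=1$ outside any given divergent sequence of small balls, and with $\kappa\geq-\varepsilon_i$ on the $i$-th ball, however fast $\varepsilon_i>0$ tends to zero.

\vspace{2mm}

\emph{1.2 The idea of the proof of Theorem \ref{A}.} We first replace the equation $\kappa_g=f$ by the inequality $\kappa_g>f$. Lohkamp \cite{Loh} showed that scalar curvature can be lowered to approximately any smaller function by a $C^0$-small change of metric. We remove the error on larger and larger compact sets. At each stage the remaining error is absorbed further out, where the inequality is still strict.

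Next, we use diffeomorphisms, as Kazdan and Warner did. The scalar curvature can be made arbitrarily large near the codimension-one skeleton of a triangulation at almost no cost elsewhere. This is an instance of the local flexibility studied by B\"ar and Hanke \cite{BH}. What is left of a simplex is a ball, and we move it to a place where $f$ is small. Therefore $\kappa_g$ need only exceed the \emph{infimum} of $f$ over suitable neighborhoods of the ends. We call this \emph{Property (D)}.

It remains to find a metric with Property (D). The main difficulty is an end along which $f_0\geq1$ but $f$ is much larger, or tends to $+\infty$. We have to shrink the metric towards that end while keeping it complete. Shrinking by a function of the distance would require a bound on the Laplacian of the distance, which we do not have. In low dimensions, curvature bounds at infinity have been improved by cutting along smooth hypersurfaces of positive scalar curvature (see \cite{Das,WZ}), but the variational problems which produce such hypersurfaces may have singular solutions in high dimensions.

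We use instead a graph of prescribed mean curvature in $M\times\R$, which is smooth in every dimension. The equation combines the regularized Jang equation of Schoen and Yau \cite{SY} with the weights of Gromov's $\mu$-bubbles \cite{Gro}. The graph is almost horizontal on both sides of a band and climbs to a prescribed height in between. Its height function has controlled gradient and Laplacian, so it can be used to change the scale (Lemma \ref{rescale}).

\vspace{2mm}

\emph{1.3 The plan of this paper.} Section 2 contains background on ends and conformal changes. In Section 3 we pass from the inequality to the equation, and in Section 4 from Property (D) to the inequality. In Section 5 we adjust a complete metric at infinity. The results stated above are proved in Section 6, and Lemma \ref{rescale} is proved in Section 7. The Appendix contains examples.

\section{Background}

Throughout, $M$ is an open manifold of dimension $n\geq3$, and all metrics are smooth.

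\subsection{Ends and branches}
Fix an exhaustion $K_1\subset K_2\subset\cdots$ of $M$ by compact connected domains with smooth boundary, such that $K_j\subset\Int K_{j+1}$ and no component of $M\setminus K_j$ is relatively compact. Put $K_0=K_{-1}=\emptyset$.

\begin{definition}
A \emph{branch of level} $j\geq1$ is the closure of a component of $M\setminus K_j$. An \emph{end} is a decreasing sequence of branches, one of each level. We call them the branches of that end.
\end{definition}

There are finitely many branches of each level, and two branches are either nested or disjoint. An end lies in $\E_-(f)$ if and only if $\inf_Uf<0$ for each of its branches $U$. It lies in $\E_0(f)$ if and only if $\inf_Uf\leq0$ for each of its branches $U$.

\begin{remark}\label{branches}
Consider a property of branches which passes to sub-branches. The maximal branches with this property are pairwise disjoint and form a locally finite family. If every end has a branch with the property, then finitely many such branches cover the complement of a compact set. This is K\"onig's lemma for the tree of branches.
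\end{remark}

\subsection{Conformal changes}
Put
$$c:=\frac{4(n-1)}{n-2}\in(4,8],\qquad p:=\frac{n+2}{n-2}.$$
For $u>0$, the metric $u^{4/(n-2)}g$ has scalar curvature
\begin{equation}\label{conf}
u^{-p}(-c\Delta_gu+\kappa_gu).
\end{equation}

\begin{lemma}\label{super}
Let $g$ be a metric on $M$ and let $V\geq0$ be a smooth function with $V\not\equiv0$. There is a smooth function $v$ with $0<v\leq1$ and $-c\Delta v+Vv>0$.
\end{lemma}

\begin{proof}
Let $\rho\geq0$ be smooth, compactly supported and not identically zero. For large $j$, solve $-c\Delta v_j+Vv_j=\rho$ on $K_j$ with $v_j=0$ on $\partial K_j$. Then $v_j\geq0$ and
$$\int c|\nabla v_j|^2+Vv_j^2=\int\rho v_j.$$
On a fixed connected compact domain on which $V\not\equiv0$, the left side controls the square of the $H^1$ norm. Hence the $v_j$ are bounded in $H^1_{loc}$, and so in $C^\infty_{loc}$. Each $v_j$ attains its maximum on the support of $\rho$, so they are uniformly bounded. A subsequence converges to a bounded positive solution $v_\rho$ on $M$.

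Choose such functions $\rho_1,\rho_2,\dots$ so that the sets $\{\rho_i>0\}$ cover $M$. A sum of the $v_{\rho_i}$ with rapidly decreasing positive coefficients has the required properties.
\end{proof}

\subsection{Lohkamp's theorem}
We use the following result for relatively compact open sets only.

\begin{theorem}\label{lohkamp}\textnormal{(\cite{Loh}, Theorem 1)}
Let $g$ be a metric on $M$ and $U\subset M$ a relatively compact open set. Let $F$ be a smooth function with $F<\kappa_g$ on $U$ and $F=\kappa_g$ outside $U$. For every $\varepsilon>0$ there is a metric $g_\varepsilon$ such that $g_\varepsilon=g$ outside the $\varepsilon$-neighborhood of $U$,
$$|\kappa_{g_\varepsilon}-F|\leq\varepsilon,\qquad\text{and}\qquad|g_\varepsilon-g|_g\leq\varepsilon.$$
\end{theorem}

\section{Lowering the Scalar Curvature}

\begin{theorem}\label{lower}
Let $g$ be a metric on $M$ and let $f\in C^\infty(M)$ satisfy $f<\kappa_g$. There is a metric $g'$ with $\kappa_{g'}=f$ and $\frac12g\leq g'\leq2g$.
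\end{theorem}

We say that a metric is \emph{$j$-exact} if its scalar curvature equals $f$ on $K_j$ and is strictly larger than $f$ on $M\setminus K_j$.

\begin{lemma}\label{step}
Let $g$ be $j$-exact, where $j\geq0$. There are $(j+1)$-exact metrics which agree with $g$ outside a fixed compact set and converge to $g$ both in $C^0(M)$ and in $C^\infty(K_{j-1})$.
\end{lemma}

\begin{proof}
Choose a smooth function $\theta:M\to[0,1]$ which vanishes exactly on $K_{j+1}$ and equals $1$ outside $K_{j+2}$. Put $F:=f+\theta(\kappa_g-f)$. Then $F=f$ on $K_{j+1}$ and $F>f$ elsewhere. Moreover $F\leq\kappa_g$, and $U:=\{F<\kappa_g\}$ is contained in $K_{j+2}\setminus K_j$. Let $g_\varepsilon$ be given by Theorem \ref{lohkamp}, and write $\Delta_\varepsilon$ and $\kappa_\varepsilon$ for its Laplacian and scalar curvature.

\vspace{2mm}
\noindent\emph{\textbf{Step 1}: A uniformly invertible operator.}

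The Dirichlet eigenvalues of $\mathcal L:=-c\Delta_g-(p-1)F$ strictly decrease along the outer parallel sets of $K_{j+4}$. So we can choose one of these sets, $D$, on which $0$ is not an eigenvalue.

Put $\mathcal L_\varepsilon:=-c\Delta_\varepsilon-(p-1)F$. Since $g_\varepsilon\to g$ in $C^0$, the bilinear form of $\mathcal L_\varepsilon$ on $H^1_0(D)$ converges in norm to that of $\mathcal L$. Therefore, for small $\varepsilon$, the operator $\mathcal L_\varepsilon$ is invertible and its inverse is uniformly bounded from $L^2(D)$ to $H^1_0(D)$. The global bound for weak solutions \cite[Theorem 8.15]{GT} uses only $C^0$ bounds on the coefficients. It gives
\begin{equation}\label{inverse}
\|\mathcal L_\varepsilon^{-1}w\|_{C^0(D)}\leq C\|w\|_{C^0(D)},
\end{equation}
with $C$ independent of $\varepsilon$.

\vspace{2mm}
\noindent\emph{\textbf{Step 2}: Solving the equation on $D$.}

By \eqref{conf}, the metric $(1+v)^{4/(n-2)}g_\varepsilon$ has scalar curvature $F$ if and only if
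\begin{equation}\label{fixed}
\mathcal L_\varepsilon v=(F-\kappa_\varepsilon)(1+v)+F\big((1+v)^p-1-pv\big).
\end{equation}
On the ball of radius $2C\varepsilon$ in $C^0(D)$, the right side has norm at most $\varepsilon+O(\varepsilon^2)$ and Lipschitz constant $O(\varepsilon)$. By \eqref{inverse} and the contraction principle, \eqref{fixed} has a solution $v_\varepsilon$ with zero boundary values and $|v_\varepsilon|\leq2C\varepsilon$. It is smooth.

Near any compact subset of $\Int D\setminus\overline U$, we have $g_\varepsilon=g$ and $\kappa_\varepsilon=F$ for small $\varepsilon$. Interior estimates show that $v_\varepsilon\to0$ smoothly on such sets. This applies to $K_{j-1}$ and to the compact subsets of $\Int D\setminus K_{j+2}$.

\vspace{2mm}
\noindent\emph{\textbf{Step 3}: Cutting off.}

Let $\chi$ be a cutoff function supported in $\Int D$ and equal to $1$ near $K_{j+3}$. Consider the metric $(1+\chi v_\varepsilon)^{4/(n-2)}g_\varepsilon$. On $K_{j+3}$ its scalar curvature is $F$. On $M\setminus\Int K_{j+3}$ it differs from $g$ only on a fixed compact set, where it converges smoothly to $g$ and where $\kappa_g>f$. Hence it is $(j+1)$-exact for small $\varepsilon$.
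\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The metric $g_0:=g$ is $0$-exact. By Lemma \ref{step}, we can choose $j$-exact metrics $g_j$ inductively so that
$$e^{-2^{-j-2}}g_j\leq g_{j+1}\leq e^{2^{-j-2}}g_j\qquad\text{and}\qquad\|g_{j+1}-g_j\|_{C^j(K_{j-1},\,g)}\leq2^{-j}.$$
They converge in $C^\infty_{loc}$ to a metric $g'$ with $\kappa_{g'}=f$ and $e^{-1/2}g\leq g'\leq e^{1/2}g$.
\end{proof}

\section{Property (D)}

\subsection{Raising the curvature along a skeleton}
Fix a smooth triangulation of $M$, and let $Z$ be its $(n-1)$-skeleton.

\begin{lemma}\label{raise}
Let $g$ be a metric on $M$, and let $\eta>0$ and $\Phi$ be continuous functions. There is a metric $g'=u^{4/(n-2)}g$ with $\frac12\leq u\leq2$ such that $\kappa_{g'}>\kappa_g-\eta$ on $M$ and $\kappa_{g'}>\Phi$ on $Z$.
\end{lemma}

\begin{proof}
For each closed $(n-1)$-simplex $\tau$, choose a smooth function $t_\tau$, defined near $\tau$, which vanishes on $\tau$ and has nonzero gradient. Choose a cutoff $\chi_\tau\geq0$, compactly supported in the domain of $t_\tau$ and equal to $1$ near $\tau$, so that the supports form a locally finite family. Choose $A_\tau>0$ with
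$$2^{-p}c\,A_\tau|\nabla t_\tau|^2>\Phi-\kappa_g+\eta\quad\text{on }\tau.$$

Fix a smooth function $\beta\geq0$ supported in $[-1,1]$ with $\beta(0)=1$. For $\delta>0$, define $w$ by $w''(t)=-A_\tau\beta(t/\delta)$ and $w(0)=w'(0)=0$. Put $v_\tau:=\chi_\tau\,w(t_\tau)$. On bounded intervals $w$ and $w'$ are $O(\delta)$. Hence
$$v_\tau=O(\delta),\qquad-\Delta v_\tau=\chi_\tau A_\tau\beta(t_\tau/\delta)|\nabla t_\tau|^2+O(\delta),$$
and the error terms are supported in the support of $\chi_\tau$. The main term of $-\Delta v_\tau$ is nonnegative, and it equals $A_\tau|\nabla t_\tau|^2$ on $\tau$.

Put $u:=1+\sum_\tau v_\tau$. By local finiteness, we can choose the numbers $\delta=\delta_\tau$ so that $|u-1|$ and the sum of the errors are smaller than any given positive continuous function. Then \eqref{conf} gives $\kappa_{g'}>\kappa_g-\eta$ on $M$, and
$$\kappa_{g'}>\kappa_g-\eta+2^{-p}c\,A_\tau|\nabla t_\tau|^2>\Phi$$
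on each $\tau$.
\end{proof}

\subsection{Moving the simplices}

\begin{definition}\label{propD}
A metric $g$ has \emph{Property (D)} with respect to $f$ if
\begin{enumerate}
\item $\kappa_g(x)>\inf_Mf$ for every $x\in M$;
\item for every end $e$ and every branch $U$ of $e$, there is a branch $U'\subset U$ of $e$ such that $\kappa_g(x)>\inf_Uf$ for every $x\in U'$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{dominate}
If some complete metric has Property (D) with respect to $f\in C^\infty(M)$, then $f$ is realizable.
\end{theorem}

\begin{proof}
Let $g$ be such a metric. Enumerate the closed $n$-simplices as $\sigma_1,\sigma_2,\dots$. Let $b_i$ be the barycenter of $\sigma_i$ and put $m_i:=\min_{\sigma_i}\kappa_g$.

\vspace{2mm}
\noindent\emph{\textbf{Step 1}: There is a diffeomorphism $\phi$ of $M$ with $f(\phi(b_i))<m_i$ for all $i$.}

In this step we count $M$ as the branch of level $0$. Say that a level $j$ is \emph{good} for $i$ if $\sigma_i$ lies in a branch $U$ of level $j$ with $\inf_Uf<m_i$. By (1) of Definition \ref{propD}, level $0$ is good for every $i$. By (2) and Remark \ref{branches}, each fixed level is good for all but finitely many $i$. Let $j(i)$ be the largest level, at most $i$, which is good for $i$. Then $j(i)\to\infty$.

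Join $b_i$, within the corresponding branch of level $j(i)$, to a point of the open set $\{f<m_i\}$. The path avoids $\Int K_{j(i)}$, so these paths form a locally finite family. Since $n\geq3$, small perturbations make them pairwise disjoint embedded arcs, still starting at $b_i$ and ending in $\{f<m_i\}$. The arcs have pairwise disjoint neighborhoods which form a locally finite family. In each neighborhood take a compactly supported diffeomorphism sending $b_i$ to the other end of the arc. Together these define $\phi$.

\vspace{2mm}
\noindent\emph{\textbf{Step 2}: There is a complete metric with scalar curvature larger than $f$.}

Put $\tilde f:=f\circ\phi$. By local finiteness, there are continuous functions $\eta>0$ and $\Phi$ such that $\eta<m_i-\tilde f(b_i)$ and $\Phi\geq\max_{\sigma_i}\tilde f$ on each $\sigma_i$. Lemma \ref{raise} gives a complete metric $g'$ with
$$\min_{\sigma_i}\kappa_{g'}>\tilde f(b_i),\qquad\min_{\partial\sigma_i}\kappa_{g'}>\max_{\sigma_i}\tilde f.$$
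So the set $C_i:=\{x\in\sigma_i\mid\kappa_{g'}(x)\leq\max_{\sigma_i}\tilde f\}$ is a compact subset of $\Int\sigma_i$, and $\tilde f<\min_{\sigma_i}\kappa_{g'}$ on a neighborhood $O_i\subset\Int\sigma_i$ of $b_i$.

Since $\Int\sigma_i$ is diffeomorphic to $\R^n$, it has a compactly supported diffeomorphism taking $C_i$ into $O_i$. These maps define a diffeomorphism $\phi'$ of $M$ which preserves each $\sigma_i$. We have $\tilde f\circ\phi'<\kappa_{g'}$ on $C_i$ by the choice of $O_i$, and on $\sigma_i\setminus C_i$ by the definition of $C_i$. Hence the push-forward of $g'$ by $\phi\circ\phi'$ is complete and has scalar curvature larger than $f$.

\vspace{2mm}
Theorem \ref{lower} now gives a complete metric with scalar curvature $f$.
\end{proof}

\section{Adjusting the Metric at Infinity}

\subsection{Shrinking}
The following lemma is proved in Section 7.

\begin{lemma}\label{rescale}
Let $(X,g)$ be a compact Riemannian manifold of dimension $n\geq3$ with $\kappa_g\geq1$. Let $t:X\to[0,100]$ be a smooth function with $|\nabla t|\leq1$ and $t(\partial X)\subset\{0,100\}$. For every $\lambda\in(0,1)$, there is a metric $g'$ on $X$ such that
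$$\kappa_{g'}\geq\tfrac12,\qquad g'=g\ \text{ on }\{t\leq1\},\qquad g'=\lambda^2g\ \text{ on }\{t\geq99\}.$$
\end{lemma}

\begin{corollary}\label{shrink}
Let $g$ be a complete metric on $M$, let $U$ be a branch with $\inf_U\kappa_g>0$, and let $d>0$. There is a metric $g'$ on $U$ such that
\begin{enumerate}
\item $g'=g$ within $g$-distance $d$ of $\partial U$;
\item every divergent path in $U$ has infinite $g'$-length;
\item $\kappa_{g'}>0$, and $\kappa_{g'}(x)\to+\infty$ as $x\to\infty$ in $U$.
\end{enumerate}
\end{corollary}

\begin{proof}
After scaling, we may assume that $\kappa_g\geq1$ on $U$. By completeness, there is a smooth proper function $t:M\to[0,\infty)$ with $|\nabla t|\leq1$. Choose numbers $a_j$, $j\geq1$, such that $a_j$ and $a_j+100$ are regular values of $t$, such that $a_{j+1}\geq a_j+100+2^j$, and such that $a_1$ exceeds the maximum of $t$ on the closed $d$-neighborhood of $\partial U$.

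Apply Lemma \ref{rescale} to $X_j:=U\cap\{a_j\leq t\leq a_j+100\}$, with the function $t-a_j$ and $\lambda=\frac12$. Call the resulting metric $g_j$. On $U$, define
$$g':=\begin{cases}g&\text{on }\{t\leq a_1\},\\ 4^{1-j}g_j&\text{on }X_j,\\ 4^{-j}g&\text{on }\{a_j+100\leq t\leq a_{j+1}\}.\end{cases}$$
This metric is smooth, and $\kappa_{g'}\geq\frac12\cdot4^{j-1}$ on $\{t\geq a_j\}$. A divergent path crosses all but finitely many of the regions in the third line, and each crossing has length at least $1$.
\end{proof}

\subsection{Expanding}
Where negative curvature is allowed, it can be made small by enlarging the metric.

\begin{lemma}\label{expand}
Let $g$ be a complete metric on $M$ and let $\varepsilon>0$. Let $P$ be the union of the maximal branches on which $\kappa_g\geq0$. There is a complete metric $g'$, equal to a constant multiple of $g$ on each of these branches, such that $\kappa_{g'}>-\varepsilon$ and $\liminf_{x\to\infty}\kappa_{g'}\geq0$.
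\end{lemma}

\begin{proof}
The set $S_j:=\partial K_j\setminus P$ is a possibly empty union of components of $\partial K_j$. Let $M_j$ be the union of the closure of $K_j\setminus(K_{j-1}\cup P)$ with the maximal branches in $P$ of level $j$. The $M_j$ cover $M$, and they meet only along the hypersurfaces $M_j\cap M_{j+1}=S_j$.

Change $g$ in small disjoint collars of the $S_j$, away from $P$, so that it becomes a product near each $S_j$. The scalar curvature is bounded below on each $M_j$, since the closure of $M_j\setminus P$ is compact. Choose $1\leq\lambda_1\leq\lambda_2\leq\cdots$ so that $\lambda_j^2g$ has scalar curvature larger than $-\varepsilon/(2j)$ on $M_j$, and give $M_j$ this metric.

Between $M_j$ and $M_{j+1}$, insert a cylinder $S_j\times[0,T_j]$, $T_j\geq1$, with the metric $ds^2+a(s)^2g|_{S_j}$. Here $a$ is nondecreasing and equals $\lambda_j$ near $0$ and $\lambda_{j+1}$ near $T_j$. The scalar curvature of the cylinder is
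$$a^{-2}\kappa_{g|_{S_j}}-2(n-1)\frac{a''}{a}-(n-1)(n-2)\frac{(a')^2}{a^2}.$$
The first term is larger than $-\varepsilon/(2j)$. So the sum is larger than $-\varepsilon/j$ if $T_j$ is large and $a$ varies slowly.

We identify the resulting manifold with $M$ by a diffeomorphism which is the identity outside the collars. The curvature bounds follow. A divergent path either crosses infinitely many cylinders or eventually stays in one of the maximal branches in $P$. In both cases its length is infinite.
\end{proof}

\subsection{The adjusted metric}

\begin{proposition}\label{adjust}
Let $f_0$ be realizable and let $\varepsilon>0$. There is a complete metric on $M$ whose scalar curvature $\kappa$ satisfies the following:
\begin{itemize}
\item[(a)] $\kappa>-\varepsilon$ and $\liminf_{x\to\infty}\kappa\geq0$;
\item[(b)] every end outside $\E_-(f_0)$ has a branch on which $\kappa>0$;
\item[(c)] every end outside $\E_0(f_0)$ has a branch on which $\kappa(x)\to+\infty$ as $x\to\infty$.
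\end{itemize}
If $f_0\geq0$ and $f_0\not\equiv0$, we can also require that $\kappa>0$ on $M$.
\end{proposition}

\begin{proof}
Let $g$ be complete with $\kappa_g=f_0$.

\vspace{2mm}
\noindent\emph{\textbf{Step 1}: There is a complete metric $g_2$ satisfying (a) and (b), with $\E_0(\kappa_{g_2})\subset\E_0(f_0)$.}

Suppose first that $f_0\geq0$ and $f_0\not\equiv0$. Apply Lemma \ref{super} with $V=f_0$, and put $u:=1+v$ and $g_2:=u^{4/(n-2)}g$. By \eqref{conf},
\begin{equation}\label{strict}
\kappa_{g_2}=u^{-p}\big(f_0+(-c\Delta v+f_0v)\big)>2^{-p}f_0\geq0.
\end{equation}
So $g_2$ has the required properties, and its scalar curvature is positive everywhere.

In the other cases, let $g_1$ and $P$ be given by Lemma \ref{expand}, with $\varepsilon/2$ in place of $\varepsilon$. Let $V\geq0$, $V\not\equiv0$, be smooth and supported in a small ball disjoint from $P$. Apply Lemma \ref{super} to $g_1$ and $V$, and write $\rho:=-c\Delta v+Vv>0$. For $0<\delta\leq1$, put $u:=1+\delta v$ and $g_2:=u^{4/(n-2)}g_1$. Then
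$$\kappa_{g_2}=u^{1-p}\kappa_{g_1}+\delta u^{-p}(\rho-Vv).$$
This is at least $\min(\kappa_{g_1},0)-\delta V$, which gives (a) for small $\delta$. On $P$ it is strictly larger than $2^{1-p}\kappa_{g_1}\geq0$. Every end outside $\E_-(f_0)$ has a branch contained in $P$, and on that branch $\kappa_{g_1}$ is a positive constant multiple of $f_0$. This gives (b) and the inclusion $\E_0(\kappa_{g_2})\subset\E_0(f_0)$.

\vspace{2mm}
\noindent\emph{\textbf{Step 2}: Arranging (c).}

Let $\{U_i\}$ be the maximal branches on which $\kappa_{g_2}$ has a positive infimum. Let $d_i$ be the diameter of $\partial U_i$ in $(M,g_2)$. On each $U_i$, replace $g_2$ by the metric of Corollary \ref{shrink} with $d=d_i$. The family $\{U_i\}$ is disjoint and locally finite, so we obtain a smooth metric $g_3$ on $M$. It satisfies (c). Its scalar curvature is positive on the $U_i$ and unchanged elsewhere. Hence (a), (b) and positivity are preserved.

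\vspace{2mm}
\noindent\textbf{Claim:} The metric $g_3$ is complete.

\vspace{2mm}
Let $\gamma:[0,1)\to M$ be a divergent path. If it eventually stays in one $U_i$, its length is infinite by Corollary \ref{shrink}. Otherwise, there are times $s_0<s_1<\cdots$, tending to $1$, at which $\gamma$ lies outside $\bigcup_i\Int U_i$.

Consider a maximal subarc of $\gamma|_{[s_0,s_k]}$ contained in some $\Int U_i$. Its endpoints lie on $\partial U_i$. If it stays within $g_2$-distance $d_i$ of $\partial U_i$, its two lengths agree. If not, its $g_3$-length is at least $d_i$, and so at least the $g_2$-distance between its endpoints. Therefore the $g_3$-length of $\gamma|_{[s_0,s_k]}$ is at least $d_{g_2}(\gamma(s_0),\gamma(s_k))$. This tends to infinity with $k$, which proves the claim.
\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{dominate}, it is enough to find a complete metric with Property (D) with respect to $f$. We take a metric $g$ from Proposition \ref{adjust}, and arrange (1) of Definition \ref{propD} as follows.

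If $f$ is negative somewhere, choose $\varepsilon>0$ with $-\varepsilon>\inf_Mf$. Then (1) follows from (a).

If $f\geq0$, then $f_0\geq0$ and $f_0\not\equiv0$ by assumption, so we may take $\kappa_g>0$. This gives (1) when $\inf_Mf=0$. When $\inf_Mf>0$, the set $\E_0(f)$ is empty, and hence so is $\E_0(f_0)$. By (c) and Remark \ref{branches}, $\kappa_g$ tends to $+\infty$ at infinity, so $\inf_M\kappa_g>0$. Multiplying $g$ by a small constant gives (1), and it preserves (a), (b) and (c).

We now check (2). Let $U$ be a branch of an end $e$. There are three cases.

\textbf{Case I:} $e\in\E_-(f)$. Then $\inf_Uf<0$. By (a), $\kappa_g>\inf_Uf$ outside a compact set.

\textbf{Case II:} $e\in\E_0(f)\setminus\E_-(f)$. Then $\inf_Uf\leq0$ and $e\notin\E_-(f_0)$. By (b), $\kappa_g>0$ on a branch of $e$.

\textbf{Case III:} $e\notin\E_0(f)$. Then $e\notin\E_0(f_0)$. By (c), $\kappa_g$ tends to $+\infty$ along a branch of $e$.

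In each case, $\kappa_g>\inf_Uf$ on every branch of $e$ of sufficiently high level.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Apply Theorem \ref{A}. For (1), let $f_0$ be the scalar curvature of any complete metric; the function $f$ is negative somewhere because $M$ has an end. For (2), take $f_0>0$, so that $\E_-(f_0)$ is empty. For (3), take $f_0\geq1$, so that $\E_0(f_0)$ is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(1) Suppose that $f$ is realizable. An end outside $\E_0(f)$ is positive, as one sees by scaling, and an end outside $\E_-(f)$ is positive or null. So the condition is necessary.

Conversely, choose pairwise disjoint branches, one for each end, which cover the complement of a compact set. A partition of unity gives a complete metric which has $\kappa\geq1$ near each positive end and $\kappa\geq0$ near each null end. Apply Theorem \ref{A} with $f_0$ equal to its scalar curvature.

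(2) The condition is sufficient by Theorem \ref{A}. It is necessary by \eqref{strict}, applied with $f_0=f$.

(3) The condition is sufficient by Corollary \ref{B}(2). It is necessary by Kazdan's theorem \cite{K1}: a manifold with a complete metric which has $\kappa\geq0$ and is not Ricci-flat also has a complete metric with $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Corollary \ref{B}(3), every smooth function on $M$ is realizable if and only if $M$ has a complete metric with $\kappa\geq1$. Wang \cite{W3} proved that the orientable $3$-manifolds with such a metric are exactly the connected sums in the statement. A capped half-cylinder gives such a metric on $\R^3$.

A contractible open $3$-manifold has one end, so Corollary \ref{B}(1) applies to every function which is negative along a divergent sequence. By \cite[Theorem 1.1]{YZ}, such a manifold has no complete metric with $\kappa\geq0$ unless it is diffeomorphic to $\R^3$.
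\end{proof}

\section{The Proof of Lemma \ref{rescale}}

Let $\hat X$ be the double of $X$, with any smooth metric extending $g$. We extend $t$ to a continuous function on $\hat X$ by reflection. The bounds $\kappa_g\geq1$ and $|\nabla t|\leq1$ will be used on $X$ only.

\subsection{The choice of constants}
Put $L:=8(n-2)\log(1/\lambda)$. Choose $r_0>0$, smaller than the injectivity radius of $\hat X$, such that the closed $r_0$-neighborhoods of $\{t\leq9\}$ and $\{t\geq91\}$ lie in $\{t<10\}$ and $\{t>90\}$ respectively. Choose $C_0>0$ such that
\begin{equation}\label{C0}
\Delta(d_{x_0}^2)\leq2r_0C_0\quad\text{on }B(x_0,r_0)\text{ for every }x_0\in\hat X,
\end{equation}
where $d_{x_0}$ is the distance from $x_0$. Put $\Lambda:=C_0+2$.

Since $80/24>\pi$, there is a smooth function $h:[0,100]\to[-\Lambda,\Lambda]$ with
\begin{equation}\label{h}
h=-\Lambda\text{ on }[0,10],\qquad h=\Lambda\text{ on }[90,100],\qquad0\leq h'\leq\frac{1+h^2}{24}.
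\end{equation}
Indeed, one can take for $\arctan h$ a suitable function with slope at most $1/24$. The function $h\circ t$ is smooth on $\hat X$.

All of these data are now fixed. Let $B$ be a large parameter, with $B\geq2\max(h')^2$ and $BL>2\Lambda$. Choose a smooth function $\psi:\R\to\R$ with $\psi'>0$ and
$$\psi(z)=\begin{cases}-\Lambda+Bz&\text{for }z\leq(\Lambda-1)/B,\\ \Lambda-B(L-z)&\text{for }z\geq L-(\Lambda-1)/B.\end{cases}$$
Thus $\psi(0)=-\Lambda$, $\psi(L)=\Lambda$, and $\psi'=B$ wherever $|\psi|\geq1$.

\subsection{The graph}
We look for a function $y$ on $\hat X$ with
\begin{equation}\label{pde}
\dv\Big(\frac{\nabla y}{\sqrt{1+|\nabla y|^2}}\Big)=\psi(y)-h(t).
\end{equation}
Let $N\subset\hat X\times\R$ be the graph of a solution. We identify it with $\hat X$, so that its metric is $g_N=g+dy^2$. Let $\nu$ be its upward unit normal, $A$ its second fundamental form and $H=\dv\nu$ its mean curvature. Put
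$$\varphi:=\langle\nu,\partial_z\rangle=(1+|\nabla y|^2)^{-1/2}\in(0,1],\qquad s:=\sqrt{1-\varphi^2}.$$
The number $s$ is the length of the horizontal part of $\nu$. Equation \eqref{pde} says that $H=h(t)-\psi(y)$. We also have
\begin{equation}\label{height}
|\nabla^Ny|\leq1,\qquad\Delta_Ny=-H\varphi.
\end{equation}

Vertical translation preserves the mean curvature. Write $\partial_z=\varphi\nu+T$, with $T$ tangent to $N$. The variation formula for $H$ gives
$$-\Delta_N\varphi-(|A|^2+\Ric(\nu,\nu))\varphi+T(H)=0,$$
where $\Ric$ is the Ricci tensor of $\hat X\times\R$. Since $T(y)=s^2$ and $T(h\circ t)=-\varphi\langle\nabla(h\circ t),\nu\rangle$, this becomes
\begin{equation}\label{jacobi}
-\Delta_N\varphi=\big(|A|^2+\Ric(\nu,\nu)+\langle\nabla(h\circ t),\nu\rangle\big)\varphi+\psi'(y)s^2.
\end{equation}

\begin{lemma}
Equation \eqref{pde} has a smooth solution with $0\leq y\leq L$.
\end{lemma}

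\begin{proof}
We use the continuity method, replacing $h$ by $\tau h$ for $\tau\in[0,1]$. For $\tau=0$ there is a constant solution. The linearized operator is invertible because $\psi'>0$.

At a maximum of $y$ we have $\psi(y)\leq\Lambda$, and at a minimum we have $\psi(y)\geq-\Lambda$. So $0\leq y\leq L$. At a minimum of $\varphi$, \eqref{jacobi} gives
$$(1-\varphi^2)\min_{[0,L]}\psi'\leq C\varphi,$$
with $C$ independent of $\tau$. This bounds $\varphi$ from below, and hence $|\nabla y|$ from above. The equation is then uniformly elliptic, and the standard estimates \cite[Chapters 13 and 6]{GT} bound all derivatives of $y$.
\end{proof}

\subsection{The curvature estimate}

\begin{lemma}\label{curv}
Put $u:=\varphi^{2/c}e^{-y/16}$. The metric $\bar g:=u^{4/(n-2)}g_N$ has $\kappa_{\bar g}>\frac12$ on $X$.
\end{lemma}

\begin{proof}
The Gauss equation reads $\kappa_{g_N}=\kappa_g-2\Ric(\nu,\nu)+H^2-|A|^2$. We combine it with \eqref{jacobi}. Since $\varphi\leq1$, $\kappa_g\geq1$ and $|\nabla t|\leq1$, we obtain on $X$
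$$-\frac{2\Delta_N\varphi}{\varphi}+\kappa_{g_N}\geq1+H^2+2\psi'(y)s^2-2h'(t)s.$$

If $|\psi(y)|\geq1$, then $\psi'(y)=B$ and
$$2Bs^2-2h's\geq-\frac{(h')^2}{2B}\geq-\frac14.$$
If $|\psi(y)|\leq1$, then $h^2\leq2H^2+2$, and \eqref{h} gives $2h's\leq\frac14+\frac16H^2$. In both cases,
\begin{equation}\label{spectral}
-\frac{2\Delta_N\varphi}{\varphi}+\kappa_{g_N}\geq\frac34+\frac12H^2.
\end{equation}

Write $\vartheta:=2/c<\frac12$ and $a:=\nabla^N\log\varphi$. Then
$$-\frac{\Delta_Nu}{u}=-\vartheta\frac{\Delta_N\varphi}{\varphi}+\vartheta|a|^2+\frac1{16}\Delta_Ny-\Big|\vartheta a-\frac1{16}\nabla^Ny\Big|^2.$$
The last square is at most $2\vartheta^2|a|^2+\frac1{128}\leq\vartheta|a|^2+\frac1{128}$. Using \eqref{height}, \eqref{spectral} and $c\leq8$, we find
$$-\frac{c\Delta_Nu}{u}+\kappa_{g_N}\geq\frac34+\frac12H^2-\frac12|H|-\frac1{16}\geq\frac9{16}.$$
Since $u\leq1$, formula \eqref{conf} gives $\kappa_{\bar g}\geq\frac9{16}u^{1-p}>\frac12$.
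\end{proof}

\subsection{The two sides of the band}

\begin{lemma}\label{flat}
As $B\to\infty$, we have $y\to0$ smoothly on $\{t\leq6\}$, and $y\to L$ smoothly on $\{t\geq94\}$.
\end{lemma}

\begin{proof}
We prove the first statement. The second follows in the same way with $L-y$ and $100-t$ in place of $y$ and $t$. Constants in this proof do not depend on $B$.

\vspace{2mm}
\noindent\emph{\textbf{Step 1}: $y\leq C_0/B$ on $\{t\leq9\}$.}

Let $t(x_0)\leq9$, and consider $\omega:=-(r_0^2-d_{x_0}^2)^{1/2}$ on $\overline{B(x_0,r_0)}$. Its outward slope at the boundary is $+\infty$, so $y-\omega$ attains its maximum at an interior point $x$. We have
$$\frac{\nabla\omega}{\sqrt{1+|\nabla\omega|^2}}=\frac{\nabla(d_{x_0}^2)}{2r_0}.$$
Comparing the Hessians of $y$ and $\omega$ at $x$, and using \eqref{pde} and \eqref{C0}, we get $\psi(y(x))+\Lambda\leq C_0$. Hence $\psi(y(x))\leq-2$, and so $By(x)=\psi(y(x))+\Lambda\leq C_0$. Since $\omega$ is smallest at $x_0$, we have $y(x_0)\leq y(x)$.

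It follows that on $\{t\leq9\}$,
\begin{equation}\label{linear}
\psi'(y)=B,\qquad H=-By,\qquad|H|\leq C_0.
\end{equation}

\vspace{2mm}
\noindent\emph{\textbf{Step 2}: A decay estimate.}

Let $b<b'\leq9$. Suppose that $q$ satisfies $0\leq q\leq m$ and $\Delta_Nq\geq\frac B2q$ on $\{t\leq b'\}$. We claim that $q\leq Cm/B$ on $\{t\leq b\}$, where $C$ depends on $b$ and $b'$.

Choose $r\leq r_0$ so that the closed $r$-neighborhood of $\{t\leq b\}$ in $(\hat X,g)$ lies in $\{t<b'\}$. Let $t(x_0)\leq b$. Since $|H|\leq C_0$, we have $\Delta_N(d_{x_0}^2)\leq C$ on $B(x_0,r)$. Consider a maximum point $x$ of $q-mr^{-2}d_{x_0}^2$ on $\overline{B(x_0,r)}$. If $x$ is on the boundary, then $q(x_0)\leq0$. Otherwise $\frac B2q(x)\leq Cmr^{-2}$ and $q(x_0)\leq q(x)$. This proves the claim.

By iterating the claim, we see that a uniformly bounded $q\geq0$ which satisfies the differential inequality on $\{t\leq b'\}$ is $O(B^{-k})$ on $\{t\leq b\}$, for every $k$.

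\vspace{2mm}
\noindent\emph{\textbf{Step 3}: Conclusion.}

On $\{t\leq9\}$ the function $h\circ t$ is constant, and $\Ric(\nu,\nu)\geq-Cs^2$. For large $B$, \eqref{jacobi} and \eqref{linear} give
$$\Delta_N(1-\varphi)\geq(B-C)s^2\geq\frac B2(1-\varphi).$$
By Step 2, $1-\varphi=O(B^{-k})$ on $\{t\leq8\}$ for every $k$. The same is therefore true of $|\nabla y|$.

On this set, \eqref{height} and \eqref{linear} now give $\Delta_Ny=B\varphi y\geq\frac B2y$. By Step 2 again, $y=O(B^{-k})$ on $\{t\leq7\}$ for every $k$. There, \eqref{pde} is a uniformly elliptic equation whose right side is $By$. The interior $C^{1,\alpha}$ and Schauder estimates bound each derivative of $y$ on $\{t\leq6\}$ by $\sup_{\{t\leq7\}}y$ times a fixed power of $B$. So all derivatives tend to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rescale}]
Our choice of $L$ gives $(e^{-L/16})^{4/(n-2)}=\lambda^2$. By Lemma \ref{flat}, as $B\to\infty$ the metric $\bar g$ converges smoothly to $g$ on $\{t\leq6\}$, and to $\lambda^2g$ on $\{t\geq94\}$. Both limits have scalar curvature at least $1$ on $X$.

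Using fixed cutoff functions of $t$, interpolate linearly between $g$ and $\bar g$ on $\{1\leq t\leq5\}$, and between $\bar g$ and $\lambda^2g$ on $\{95\leq t\leq99\}$. For large $B$, the resulting metric has scalar curvature at least $\frac12$ on $\{t\leq6\}\cup\{t\geq94\}$. On the rest of $X$ it equals $\bar g$, and Lemma \ref{curv} applies.
\end{proof}

\section*{Appendix: Examples}

Let $n\geq3$. We use the following fact. An end of the form $T^{n-1}\times[0,\infty)$ carries a flat metric, and it is not positive, because torical bands with $\kappa\geq1$ have bounded width \cite{Z}. Such an end is therefore null.

\vspace{2mm}
\noindent\textbf{A.1 Euclidean space.} A capped half-cylinder is a complete metric of uniformly positive scalar curvature on $\R^n$. By Corollary \ref{B}(3), every smooth function on $\R^n$ is realizable.

\vspace{2mm}
\noindent\textbf{A.2 The manifold $\R^2\times T^{n-2}$.} Its only end is null, and the product of a paraboloid with a flat torus has $\kappa>0$. By Corollary \ref{B}(2), a smooth function $f$ is realizable if and only if $\liminf_{x\to\infty}f\leq0$. This is the same condition that Kazdan and Warner found for the plane.

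\vspace{2mm}
\noindent\textbf{A.3 The manifold $\R\times T^{n-1}$.} Both ends are null. There is a complete flat metric, but no complete metric with $\kappa>0$ \cite{GL}. By Corollary \ref{C}, a smooth function $f$ is realizable if and only if either $f\equiv0$, or $f$ is negative somewhere and has lower limit at most zero at each end.

\vspace{2mm}
\noindent\textbf{A.4 Interiors of compact manifolds.} Let $M$ be the interior of a compact connected manifold with non-empty boundary, and suppose that the boundary has a metric of positive scalar curvature. Product metrics show that all ends of $M$ are positive. By Corollary \ref{C}(1), every smooth function which is negative somewhere is realizable, exactly as on a closed manifold.

\vspace{2mm}
\noindent\textbf{A.5 Contractible $3$-manifolds.} Let $M$ be a contractible open $3$-manifold other than $\R^3$. Its end is not positive (see \cite{CWY} and \cite[Theorem 2.6]{BG}), so no function with positive lower limit at infinity is realizable. Together with Corollary \ref{D}, this leaves one family: the functions which are negative somewhere, nonnegative outside a compact set, and have lower limit zero. By Corollary \ref{C}(1), either all of them are realizable or none is, according as the end of $M$ is null or negative. We do not address this alternative here.

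\end{document}
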